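# The random-cluster model with $1\le q\le 2$: rapid mixing on every graph and uniqueness on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanca and Sinclair showed that random-cluster dynamics can be exponentially slow for every cluster weight $q>2$. We prove that $2$ is the exact threshold. For $1\le q\le2$, the heat-bath dynamics mixes in $O(m^2\log m)$ steps on every graph with $m$ edges, for all edge parameters. This gives an FPRAS for the Tutte polynomial in the strip $1<(x-1)(y-1)<2$, the part of the quadrant $x,y>1$ where neither an FPRAS nor hardness was known. For the same $q$, we prove that the random-cluster measure on $\mathbb Z^d$ is unique for all $d$ and $p$, and that the susceptibility diverges at $p_c$. All the results follow from one recursion, whose coefficients are nonnegative exactly when $1\le q\le 2$.

## 1. Introduction

Let $G=(V,E)$ be a finite multigraph with $n$ vertices and $m\ge1$ edges. Given $q>0$ and $p_e\in(0,1)$, the *random-cluster measure* on sets $\omega\subseteq E$ of open edges is
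$$\phi(\omega)\propto q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),$$
where $k(\omega)$ counts the components of $(V,\omega)$. Boundary conditions are identifications of vertices, so they are included. Write $1_{ab}$ for the indicator of the event $a\leftrightarrow b$ that $a$ and $b$ are connected in $\omega$. Put
$$\tau(a,b)=\phi(a\leftrightarrow b),\qquad t_e=\frac{p_e}{p_e+q(1-p_e)}.$$

Given the other edges, $e$ is open with probability $r_e(\omega)$, which equals $p_e$ if the endpoints of $e$ are connected in $\omega-e$, and $t_e$ otherwise. The *heat-bath dynamics* repeatedly resamples a uniformly chosen edge from this conditional law. Its mixing time $t_{\rm mix}(\varepsilon)$ is the number of steps needed to come within total variation distance $\varepsilon$ of $\phi$ from the worst start.

### Previous results

For sampling and counting on general graphs, the following was known.

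- **$q\le1$.** Anari, Liu, Oveis Gharan and Vinzant [5] gave a fully polynomial randomized approximation scheme (FPRAS) for the partition function.
- **$q=2$.** Jerrum and Sinclair [19] gave an FPRAS, and Guo and Jerrum [18] proved polynomial mixing. Feng, Guo and Zhang [13] recently obtained $t_{\rm mix}(\varepsilon)\le\lceil 2mn\ln(2m/\varepsilon)\rceil$. These proofs use the even-subgraph expansion of the Ising model.
- **$q>2$.** Approximating the partition function is #BIS-hard, by Goldberg and Jerrum [16]. Blanca and Sinclair [7] proved that mixing on the complete graph can take $e^{\Omega(\sqrt n)}$ steps, later improved to $e^{\Omega(n)}$ in [15].
- **$1<q<2$.** To our knowledge, the best algorithm for general graphs is that of Liu and Yin [22], with running time $\exp(\tilde O(m^{1/3}))$. Polynomial bounds were known in special cases, including dense graphs [4], the complete graph [7, 9], and $\mathbb Z^2$ away from criticality [8]. On the critical two-dimensional torus, [14] gives a quasi-polynomial bound.

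The corresponding static question is whether the free and wired measures $\phi_p^0,\phi_p^1$ on $\mathbb Z^d$ coincide. For $q\ge1$ they do for all but countably many $p$ [17]. Equality for all $p$ was known for $d=2$ and $1\le q\le4$ [12], and for $q=2$ in all dimensions [2, 10, 25]. It fails for integer $q\ge3$ in high dimensions [6]. To our knowledge, it was open for every $1<q<2$ and $d\ge3$.

### New results

**Theorem 1 (rapid mixing).** *Let $1\le q\le2$, and let $G$ and $(p_e)$ be arbitrary.*

*(a) $t_{\rm mix}(\varepsilon)\le\lceil 2m^2\ln(m/\varepsilon)\rceil$.*

*(b) If $G$ is simple, then $t_{\rm mix}(1/4)=O(mn\log^2n)$, with an absolute constant.*

*(c) $t_{\rm mix}(\varepsilon)\le\lceil2(1+D\chi)\,m\ln(m/\varepsilon)\rceil$, where $D=\max_v\sum_{e\ni v}t_e$ and $\chi=\max_a\sum_b\tau(a,b)$.*

Together with [7], this shows that for fixed $q\ge1$ the dynamics mixes in polynomial time for all graphs and all edge parameters **if and only if $q\le2$**.

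**Corollary 2.** *For rational $x,y>1$ with $1\le(x-1)(y-1)\le2$, the Tutte polynomial $T_G(x,y)$ has an FPRAS on all graphs. For $1\le q\le2$, the measure $\phi$ can be sampled exactly with $O(m^2\log(2m))$ expected edge updates. If moreover $p_e\equiv p$, the Chayes–Machta dynamics has spectral gap at least $1/(8m^2)$.*

With [5] and [16], this completes the classification for $x,y>1$: there is an FPRAS if $(x-1)(y-1)\le2$, and the problem is #BIS-hard otherwise.

**Theorem 3 (uniqueness).** *Let $1\le q\le2$ and $d\ge2$.*

*(a) $\phi^0_p=\phi^1_p$ on $\mathbb Z^d$ for every $p\in(0,1)$. Hence the infinite-volume random-cluster measure $\phi_p$ is unique, and the pressure is continuously differentiable in $p$.*

*(b) The susceptibility $\chi(p)=\sum_x\phi_p(0\leftrightarrow x)$ satisfies $\chi(p_c)=\infty$, and $\chi(p)\ge 1/(4d(p_c-p))$ for $p<p_c$.*

Thus the transition has no latent heat in any dimension. We do not prove that there is no infinite cluster at $p_c$.

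We also obtain two correlation inequalities. An *arc* $(e,x,y)$ is a non-loop edge $e$ with an ordering $x,y$ of its endpoints. Put $\nabla_ef(\omega)=f(\omega+e)-f(\omega-e)$.

**Theorem 4.** *Let $1\le q\le2$ and $a,b\in V$.*

*(a) For every increasing function $f$,*
$$\operatorname{Cov}_\phi(f,1_{ab})\le\sum_{(e,x,y)}t_e\,\phi\big[\nabla_ef\,;\ e\text{ closed},\ a\leftrightarrow x\big]\,\tau(y,b).$$

*(b) (Simon–Lieb inequality.) Let $a\in S\subset V$ and $b\notin S$. Let $\tau_{E[S]}$ be the connection probability for the model on the subgraph induced by $S$. Then*
$$\tau(a,b)\le\sum_{(e,x,y):\ x\in S,\ y\notin S}\tau_{E[S]}(a,x)\,t_e\,\tau(y,b).$$

Part (b) is classical for $q=1$ and for $q=2$ [21, 26].

### Sources of ideas

At $q=2$, our recursion generates the path expansion of Ising correlations, as in Aizenman's backbone representation [1]. At $q=1$ it is a depth-first exploration. Theorem 4(a) resembles the decision-tree inequality of [11]. That inequality involves the covariances of $f$ with edge variables, whereas ours involves the gradients $\nabla_ef$, which the dynamics controls.

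The reduction of mixing to a "monotone edge-count Poincaré inequality" is due to Feng, Guo and Zhang [13], who also contract highly connected subgraphs. In Section 5 we show that a weak external field selects the same state as a strong one. This strategy is familiar for the Ising model, where it rests on the Lee–Yang theorem [23]. The deduction of Theorem 3(b) from Theorem 4 follows [3, 21, 26].

## 2. The recursion

From now on $1\le q\le2$. Let $\operatorname{cyc}(\omega)=|\omega|-n+k(\omega)$ be the cycle rank. For $\omega\subseteq H\subseteq E$ and a function $F$ on subsets of $H$, define
$$W_H(\omega)=q^{\operatorname{cyc}(\omega)}\prod_{e\in\omega}t_e\prod_{e\in H\setminus\omega}(1-t_e),\qquad [F]_H=\sum_{\omega\subseteq H}W_H(\omega)F(\omega),\qquad Z_H=[1]_H.$$
Since $t_e/(1-t_e)=p_e/(q(1-p_e))$, the measure $\phi_H=W_H/Z_H$ is the random-cluster measure on $(V,H)$. Its connection probabilities are denoted $\tau_H$.

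We use two standard facts for $q\ge1$ [17, Ch. 3]. Increasing functions are positively correlated under $\phi_H$ (the FKG inequality). Also, $\phi_H$ is stochastically increasing in $H$ and in each $p_e$.

**Removing an edge.** Let $e=ac\in H$ and $t=t_e$. On subsets of $H-e$, define
$$F^0(\omega)=F(\omega),\qquad F^1(\omega)=F(\omega+e),\qquad \bar F=(1-t)F^0+tF^1.$$
Opening $e$ raises the cycle rank by $1_{ac}$. Therefore
$$[F]_H=(1-t)[F^0]_{H-e}+t\,[q^{1_{ac}}F^1]_{H-e},\tag{1}$$
$$Z_H/Z_{H-e}=1+(q-1)\,t\,\tau_{H-e}(a,c)\ge1.\tag{2}$$
For increasing $f$, the bound $r_e\ge t$ and monotonicity in $H$ give
$$\phi_H(f)\ge\phi_{H-e}(\bar f).\tag{3}$$

**Removing a cluster.** Let $K$ be a possible open cluster of $a$, that is, a connected subgraph of $(V,H)$ containing $a$. Let $H_K$ be the set of edges of $H$ with no endpoint in $K$, and put $w_H(K)=W_{H\setminus H_K}(E(K))$. The configurations in which $a$ has cluster $K$ are the sets $E(K)\cup\xi$ with $\xi\subseteq H_K$. Cycle rank is additive over components, so
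$$W_H(E(K)\cup\xi)=w_H(K)\,W_{H_K}(\xi).\tag{4}$$
Note that $(H-e)_K=H_K$ when $e$ is incident to $a$.

**Lemma 5.** *Let $e=ac\in H$, $t=t_e$ and $z\in V$. For every function $F$,*
$$[F1_{az}]_H=[\bar F1_{az}]_{H-e}+t(q-1)[F^11_{cz}]_{H-e}+t(2-q)\sum_{K\not\ni c}w_{H-e}(K)\,[F^K1_{cz}]_{H_K}.\tag{5}$$
*The sum is over possible clusters of $a$ in $H-e$ that avoid $c$, and $F^K(\xi)=F(\xi\cup E(K)\cup\{e\})$.*

*Proof.* For $\omega\subseteq H-e$ we have
$$q^{1_{ac}(\omega)}\,1_{az}(\omega+e)=1_{az}(\omega)+(q-1)1_{cz}(\omega)+(2-q)1_{cz}(\omega)\big(1-1_{ac}(\omega)\big).$$
Indeed, both sides equal $q1_{az}$ if $a\leftrightarrow c$, and both equal $1_{az}+1_{cz}$ otherwise. Insert this in (1), applied to $F1_{az}$, and expand the last term using (4). ∎

Each term on the right of (5) has the same form as the left side, a smaller edge set, and a nonnegative coefficient.

Taking $F=1$, and writing $K$ for the random cluster of $a$, gives
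$$\frac{Z_H}{Z_{H-e}}\tau_H(a,z)=\tau_{H-e}(a,z)+t(q-1)\tau_{H-e}(c,z)+t(2-q)\,\phi_{H-e}\big[\tau_{H_K}(c,z);\,c\notin K\big].\tag{6}$$
By (2) and monotonicity, it follows that
$$\tau_H(a,z)\le\tau_{H-e}(a,z)+t\,\tau_{H-e}(c,z).\tag{7}$$

## 3. Proof of Theorem 4

### Part (a)

Fix $b$, and keep $\tau=\tau_E$ throughout. For $H\subseteq E$ and an increasing function $f$ on subsets of $H$, set
$$\mathcal C_H(f,a)=\big[(f-\phi_H(f))1_{ab}\big]_H,$$
$$\mathcal D_H(f,a)=\sum_{(e',x,y):\ e'\in H}t_{e'}(1-t_{e'})\,\tau(y,b)\,[\nabla_{e'}f\;1_{ax}]_{H-e'}.$$
We prove $\mathcal C_H(f,a)\le\mathcal D_H(f,a)$ for all such $f$ and all $a$, by induction on $|H|$. Dividing the case $H=E$ by $Z_E$ gives the theorem.

If no non-loop edge of $H$ meets $a$, then $1_{ab}$ is constant and $\mathcal C_H=0\le\mathcal D_H$. Otherwise choose such an edge $e=ac$ and put $t=t_e$. Subtract a constant from $f$ so that $\phi_H(f)=0$.

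Apply (5) with $F=f$ and $z=b$. In each resulting term use
$$[F1_{vb}]_J=\mathcal C_J(F,v)+[F]_J\,\tau_J(v,b).$$
Together with (4), this gives
$$\begin{aligned}\mathcal C_H(f,a)={}&\mathcal C_{H-e}(\bar f,a)+t(q-1)\,\mathcal C_{H-e}(f^1,c)+t(2-q)\sum_{K\not\ni c}w_{H-e}(K)\,\mathcal C_{H_K}(f^K,c)\\&+[\bar f]_{H-e}\,\tau_{H-e}(a,b)+t\,[f^1\psi]_{H-e}.\end{aligned}\tag{8}$$
Here, with $K$ the cluster of $a$ in $\omega\subseteq H-e$,
$$\psi(\omega)=(q-1)\,\tau_{H-e}(c,b)+(2-q)\,\mathbf 1\{c\notin K\}\,\tau_{H_K}(c,b).$$

*The second line of (8).* By (3), $[\bar f]_{H-e}\le0$. As $\omega$ grows, $K$ grows and $H_K$ shrinks, so $\psi$ is decreasing. Also $0\le\psi\le\tau(c,b)$. By FKG and the identity $f^1=\bar f+(1-t)\nabla_ef$,
$$[f^1\psi]_{H-e}\le\phi_{H-e}(\psi)\,[f^1]_{H-e}\le\tau(c,b)\,(1-t)\,[\nabla_ef]_{H-e}.$$
So the second line is at most $t(1-t)\tau(c,b)[\nabla_ef]_{H-e}$. This is the term of $\mathcal D_H(f,a)$ indexed by the arc $(e,a,c)$.

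*The first line of (8).* The functions $\bar f$, $f^1$ and $f^K$ are increasing, and their coefficients are nonnegative. By induction we may bound each $\mathcal C$ by the corresponding $\mathcal D$. For an arc $(e',x,y)$ with $e'\ne e$, put $F=\nabla_{e'}f\ge0$. The total coefficient of $t_{e'}(1-t_{e'})\tau(y,b)$ is then
$$[\bar F1_{ax}]_{H-e-e'}+t(q-1)[F^11_{cx}]_{H-e-e'}+t(2-q)\sum_{K\not\ni c:\ e'\in H_K}w_{H-e}(K)\,[F^K1_{cx}]_{H_K-e'}.\tag{9}$$
If $e'\in H_K$, then $K$ is a possible cluster in $H-e-e'$, and $w_{H-e}(K)=w_{H-e-e'}(K)$. Hence (9) is the right side of (5) for the edge set $H-e'$ and $z=x$, with some nonnegative terms omitted. It is therefore at most $[\nabla_{e'}f\,1_{ax}]_{H-e'}$, the corresponding coefficient in $\mathcal D_H(f,a)$.

The unused term of $\mathcal D_H(f,a)$, indexed by $(e,c,a)$, is nonnegative. This completes the induction. ∎

### Part (b)

Let $H[S]$ be the set of edges of $H$ with both endpoints in $S$. For $a\in S$, put
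$$v_H(a)=\sum_{(e',x,y):\ e'\in H,\ x\in S,\ y\notin S}\tau_{H[S]}(a,x)\,t_{e'}\,\tau(y,b).$$
This is increasing in $H$. We show that $\tau_H(a,b)\le v_H(a)$ for all $a\in S$, by induction on $|H|$.

If no non-loop edge of $H$ meets $a$, then $\tau_H(a,b)=0$. Otherwise take such an edge $e=ac$ and put $t=t_e$. If $c\notin S$, then (7) and induction give
$$\tau_H(a,b)\le v_{H-e}(a)+t\,\tau(c,b)=v_H(a).$$
If $c\in S$, then (6) and induction give
$$\frac{Z_H}{Z_{H-e}}\tau_H(a,b)\le v_{H-e}(a)+t(q-1)v_{H-e}(c)+t(2-q)\,\phi_{H-e}\big[v_{H_K}(c);\,c\notin K\big].$$
The last integrand is decreasing, so replacing $\phi_{H-e}$ by $\phi_{H[S]-e}$ can only increase the right side. Now apply (6) to $H[S]$, with $z=x$, for each arc in the definition of $v_H$. The right side is at most $(Z_{H[S]}/Z_{H[S]-e})\,v_H(a)$. By (2), $Z_{H[S]}/Z_{H[S]-e}\le Z_H/Z_{H-e}$, which completes the induction. ∎

## 4. Mixing and algorithms

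Let $\omega_e$ be the indicator that $e$ is open, and let $N=\sum_e\omega_e$. Define
$$I_e(f)=\phi[r_e(1-r_e)\nabla_ef]=\phi[f\,(\omega_e-r_e)].$$
The equality follows by conditioning on the edges other than $e$.

**Proposition 6.** *For every increasing $f$,*
$$\operatorname{Cov}_\phi(f,N)\le A\sum_eI_e(f),\qquad A=\min\Big\{2m,\ \ 2+2\sum_{e\text{ not a loop}}t_e,\ \ 2+2D\chi\Big\}.$$

*Proof.* Fix $e=ab$ and put $\alpha=\phi(e\text{ closed})$. Note that $\phi_{E-e}=\phi(\cdot\mid e\text{ closed})$. Shift $f$ so that $\phi_{E-e}(f^0)=0$. Then $\phi[(1-\omega_e)f]=0$, so $\operatorname{Cov}_\phi(f,\omega_e)=\alpha\,\phi[\omega_ef]$.

Writing $f^1=\nabla_ef+f^0$ and using (1), we get
$$\operatorname{Cov}_\phi(f,\omega_e)=\alpha\,\phi[r_e\nabla_ef]+(q-1)\,t_e\,\frac{Z_{E-e}}{Z_E}\,\alpha\operatorname{Cov}_{\phi_{E-e}}(f^0,1_{ab}).$$
Since $\alpha\le1-t_e\le q(1-p_e)\le2(1-r_e)$, the first term is at most $2I_e(f)$. The second term vanishes if $e$ is a loop. Otherwise Theorem 4(a), applied to $E-e$, gives
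$$\alpha\operatorname{Cov}_{\phi_{E-e}}(f^0,1_{ab})\le\sum_{(e',x,y):\ e'\ne e}t_{e'}\,\phi[\nabla_{e'}f;\,e'\text{ closed}]\,\tau(y,b).$$
As $t_{e'}\le r_{e'}$, we have $t_{e'}\phi[\nabla_{e'}f;\,e'\text{ closed}]\le I_{e'}(f)$. Using (2), we conclude that
$$\operatorname{Cov}_\phi(f,\omega_e)\le2I_e(f)+\mathbf 1\{a\ne b\}\,t_e\sum_{(e',x,y):\ e'\ne e}\tau(y,b)\,I_{e'}(f).$$

Sum over $e$, writing $b_e$ for the chosen endpoint. For $e'=xy$, the coefficient of $I_{e'}(f)\ge0$ is at most
$$2+\sum_{e\ne e',\ e\text{ not a loop}}t_e\big(\tau(x,b_e)+\tau(y,b_e)\big)\le A.\qquad∎$$

### Proof of Theorem 1(a) and (c)

This step follows [13]. Drive all copies of the chain with the same uniform edge $e$ and uniform $U\in[0,1]$, making $e$ open exactly when $U\le r_e$. Since $r_e$ is increasing, this coupling preserves inclusion. In particular, the transition operator $P$ preserves increasing functions.

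Let $X^+_s$ and $X^-_s$ start from $E$ and $\varnothing$, and put $\Delta_s=\mathbb E|X_s^+\setminus X_s^-|$. The function
$$f_s=P^s\Big(\frac{\mathbf 1\{\omega=E\}}{\phi(\omega=E)}-\frac{\mathbf 1\{\omega=\varnothing\}}{\phi(\omega=\varnothing)}\Big)$$
is increasing and has mean zero. By reversibility, $\Delta_s=\phi[f_sN]=\operatorname{Cov}_\phi(f_s,N)$. Since $N-PN=\frac1m\sum_e(\omega_e-r_e)$, Proposition 6 gives
$$\Delta_s-\Delta_{s+1}=\phi[f_s(N-PN)]=\frac1m\sum_eI_e(f_s)\ge\frac{\Delta_s}{mA}.$$
Hence
$$\Pr(X_s^+\ne X_s^-)\le\Delta_s\le m\Big(1-\frac1{mA}\Big)^s.\tag{10}$$
Every copy, including a stationary one, lies between $X_s^-$ and $X_s^+$. This proves (a) and (c). ∎

**Remark.** Iterating (7) bounds $\tau(a,b)$ by the sum of $\prod t_e$ over trails from $a$ to $b$. Suppose the maximum degree is $\Delta$ and $(\Delta-1)\max_et_e\le1-\delta$. Then $D\le2$ and $\chi\le1+2/\delta$, so (c) gives mixing in $O(\delta^{-1}m\log m)$ steps. On the complete graph with $p=\lambda/n$ and fixed $\lambda<q$, this is $O(n^2\log n)$. It confirms the $\tilde O(n^2)$ bound conjectured in [7] throughout the subcritical regime for $q\le2$.

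### Proof of Theorem 1(b)

By (a) we may assume $n$ is large. Give $e$ weight $t_e$, and put $\sigma=40\ln n$. Starting from the single part $V$, repeatedly split any part whose induced subgraph has a cut of weight less than $\sigma$, along that cut. There are fewer than $n$ splits. So the edges between the final parts have total weight at most $\sigma n$, and every cut within a part has weight at least $\sigma$.

Let $G'$ be obtained by identifying each part to a single vertex, keeping internal edges as loops. Proposition 6 holds on $G'$ with constant $A'=2+2\sigma n$.

Call a configuration *good* if every cut within every part contains at least two open edges. In a good configuration each part stays connected after any one edge is deleted. Hence every $r_e$ is the same in $G$ and in $G'$.

Let $\xi$ be independent percolation with parameters $t_e$. If $Y$ counts its open edges in a cut of weight $w$, then $\Pr(Y\le1)\le2\,\mathbb E2^{-Y}\le2e^{-w/2}$. By the cut-counting theorem [20], a weighted graph on at most $n$ vertices with minimum cut at least $\sigma$ has at most $n^{2j}$ cuts of weight at most $j\sigma$, for each integer $j\ge1$. Therefore
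$$\Pr(\xi\text{ is not good})\le n\sum_{j\ge1}n^{2j+2}\cdot2n^{-20j}\le4n^{-15}.$$

Run a stationary percolation chain $\xi_s$ with the same updates $(e,U)$ and thresholds $t_e$. With probability at least $9/10$, every edge has been updated by time $s_0=\lceil m\ln(10m)\rceil$. In that case $X_s^\pm\supseteq\xi_s$ for all $s\ge s_0$. From then on, $X^\pm$ follow the dynamics of $G'$ for as long as $\xi_s$ is good.

By (10), all copies of the dynamics of $G'$ coalesce within $s_1=\lceil mA'\ln(10m)\rceil$ further steps with probability at least $9/10$. Thus
$$\Pr(X^+_{s_0+s_1}\ne X^-_{s_0+s_1})\le\tfrac15+4n^{-15}s_1\le\tfrac14,$$
and $s_0+s_1=O(mn\log^2n)$. ∎

### Proof of Corollary 2

Take $q=(x-1)(y-1)$ and $t_e=1/x$. The subgraph expansion of the Tutte polynomial gives
$$T_G(x,y)=x^m(x-1)^{-\operatorname{cyc}(E)}Z_E.$$
Order the edges as $e_i=a_ib_i$, and let $H_i=\{e_1,\dots,e_i\}$. By (2),
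$$Z_E=\prod_{i=1}^m\phi_{H_{i-1}}\big[1+(q-1)t_{e_i}1_{a_ib_i}\big].$$
Each integrand lies in $[1,2]$. For $\varepsilon\in(0,1)$, estimate each factor by the mean of $J=\lceil4m/\varepsilon^2\rceil$ independent samples. With exact samples, the product is unbiased and has relative variance at most $(1+\frac1{4J})^m-1\le\varepsilon^2/8$. It therefore has relative error at most $\varepsilon$ with probability at least $7/8$.

Theorem 1(a) supplies samples with total variation error $1/(8mJ)$ in polynomial time. Using these, the success probability is at least $3/4$, so we have an FPRAS.

Exact sampling follows from (10) by monotone coupling from the past [24]. By (10), the heat-bath spectral gap is at least $1/(2m^2)$. On every graph, the Chayes–Machta gap is at least $q^{-2}$ times the heat-bath gap [7, §5.3]. ∎

## 5. Uniqueness on $\mathbb Z^d$

### 5.1 Comparing two external fields

Take a finite simple graph with edge set $E^\circ$. Add a *ghost* vertex $g$, joined to every other vertex by one edge, and let $E$ be the full edge set. Consider two sets of parameters, unprimed and primed, which agree on $E^\circ$. On ghost edges let $t_e=\eta$ and $t'_e=\eta'=\kappa\eta$, where $\kappa\ge1$.

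Let $\mathcal F_\ell(a)$ be the family of sets of exactly $\ell$ edges of $E^\circ$ lying in the ball of radius $\ell$ about $a$. Distances are measured in $E^\circ$, and a maximum over an empty family is $0$.

**Lemma 7.** *The ratio $\rho(F)=\phi'(F\text{ closed})/\phi(F\text{ closed})$ is decreasing in $F\subseteq E^\circ$. For $a\ne g$ and $\ell\ge1$,*
$$\tau'(a,g)\le\kappa\Big(\max_{F\in\mathcal F_\ell(a)}\rho(F)\Big)\tau(a,g)+2^\ell\eta'.$$

*Proof.* By (2) and monotonicity in the parameters, $R(H)=Z'_H/Z_H$ is increasing in $H$. Since
$$\phi(F\text{ closed})=\frac{Z_{E\setminus F}}{Z_E}\prod_{e\in F}(1-t_e),$$
we have $\rho(F)=R(E\setminus F)/R(E)$. This proves the first claim.

Put $Y_H(a)=[1_{ag}]_H$ and
$$R_\ell(H,a)=\max\{R(H\setminus F):F\in\mathcal F_\ell(a),\ F\subseteq H\},$$
so that $R_0(H,a)=R(H)$. Let $\delta_0=0$, and let $\delta_\ell=2^\ell\eta'$ for $\ell\ge1$. We prove by induction on $|H|$ that
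$$Y'_H(a)\le\kappa R_\ell(H,a)\,Y_H(a)+\delta_\ell Z'_H\qquad\text{for all }a\ne g,\ \ell\ge0.\tag{11}$$
Dividing the case $H=E$ by $Z'_E$ gives the lemma.

If no edge of $H\cap E^\circ$ meets $a$, then $\tau'_H(a,g)=\kappa\tau_H(a,g)\le\eta'$. The equality gives (11) for $\ell=0$, and the inequality gives it for $\ell\ge1$.

Otherwise take $e=ac\in H\cap E^\circ$ and put $t=t_e=t'_e$. By (5),
$$Y_H(a)=Y_{H-e}(a)+t(q-1)Y_{H-e}(c)+t(2-q)\sum_{K\not\ni c,g}w_{H-e}(K)\,Y_{H_K}(c),\tag{12}$$
because clusters containing $g$ contribute zero. The same identity holds with primes. All ghost edges meeting such a cluster $K$ are closed, so $w'_{H-e}(K)\le w_{H-e}(K)$.

Let $\ell^-=\max(\ell-1,0)$. Every pair $(H^*,a^*)$ on the right of (12) has $H^*\subseteq H-e$ and $a^*\in\{a,c\}$. Hence
$$R_{\ell^-}(H^*,a^*)\le R_\ell(H,a).$$
For $\ell=0$ this is monotonicity of $R$. For $\ell\ge1$, add $e$ to the maximizing set and then use monotonicity.

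Apply the induction hypothesis with $\ell^-$ to each term of the primed version of (12). By the unprimed version, the main terms sum to at most $\kappa R_\ell(H,a)Y_H(a)$. By (4) and (2), the error terms sum to at most $\delta_{\ell^-}(1+t)Z'_{H-e}\le\delta_\ell Z'_H$. ∎

### 5.2 Proof of Theorem 3(a)

Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, and write $\preceq$ for stochastic domination. We use the following standard facts for $q\ge1$ [17, Chs. 4 and 5].

1. The free and wired measures on $\Lambda_r$ converge to automorphism-invariant, tail-trivial measures $\phi^0_p\preceq\phi^1_p$. Every infinite-volume random-cluster measure lies between them.
2. $\phi^1_p\preceq\phi^0_{p'}$ whenever $p<p'$. This follows from uniqueness off a countable set.
3. Stochastically ordered measures with the same one-edge marginals are equal. The pressure, which is convex in $\ln\frac p{1-p}$, is differentiable at $p$ exactly when $\phi^0_p=\phi^1_p$.
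4. For each fixed $v$, $\phi^1_{\Lambda_r,p}(v\leftrightarrow\partial\Lambda_r)\to\phi_p^1(0\leftrightarrow\infty)$ as $r\to\infty$.

The case $q=1$ is trivial, so assume $\gamma=1-1/q>0$. Fix $p$ and put $\beta_0=\ln\frac p{1-p}$. Let $u^0\le u^1$ be the edge densities of $\phi^0_p$ and $\phi^1_p$, and let $\theta=\phi^1_p(0\leftrightarrow\infty)$. It suffices to show that $u^0=u^1$.

We will lower $\beta_0$ by $\epsilon$, add a field $s\epsilon$, and let $\epsilon\to0$. We show that the limit is wired for large $s$, and that it stays wired when $s$ is halved. On the other hand, its edge density is at most $u^0+O(s)$.

**Setup.** Let $\nu=\nu_{L,\beta,h}$ be the random-cluster measure on the torus $(\mathbb Z/L\mathbb Z)^d$ with a ghost vertex. Torus edges have $p_e/(1-p_e)=e^\beta$, and ghost edges have $p_e=1-e^{-h}$. Let $u$ be the probability that a given torus edge is open, and let $M=\nu(0\leftrightarrow g)$.

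Summing out the ghost edges gives a torus configuration $\omega$ the weight
$$e^{\beta|\omega|}\prod_C\big(1+(q-1)e^{-h|C|}\big),$$
where $C$ runs over the vertex sets of its components. The logarithm of the total weight is convex in $(\beta,h)$, since the total is a positive combination of exponentials of linear functions. Given $\omega$, a component $C$ is not joined to $g$ with probability $qe^{-h|C|}/(1+(q-1)e^{-h|C|})$. So the gradient of this logarithm is $L^d\,(d\,u,\ \gamma(M-1))$. Monotonicity of the gradient gives, for any two parameter points,
$$d\,(u-\tilde u)(\beta-\tilde\beta)+\gamma\,(M-\tilde M)(h-\tilde h)\ge0.\tag{13}$$

Below, limits are taken first as $L\to\infty$ and then as $\epsilon=1/j\to0$. By a diagonal argument, we use subsequences along which all of the countably many probabilities involved converge.

For $s\in\{2^i:i\in\mathbb Z\}$, take $(\beta,h)=(\beta_0-\epsilon,s\epsilon)$. Let $\mu_s$ be the limiting local law of the lattice edges, and let $u_s$ and $M_s$ be the limits of $u$ and $M$.

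**Step 1.** We show that $\mu_s\preceq\phi^1_p$ and
$$0\le u^1-u_s\le2(\theta-M_s).\tag{14}$$

Let $B$ be the event that all ghost edges at $\partial\Lambda_r$ are open. By FKG, $\nu\preceq\nu(\cdot\mid B)$. Inside $\Lambda_r$, the conditioned measure is the wired measure with field $h$. It does not depend on large $L$, and it tends to $\phi^1_{\Lambda_r,p}$ as $(\beta,h)\to(\beta_0,0)$. Letting $r\to\infty$ shows that every limit with $(\beta,h)\to(\beta_0,0)$ is dominated by $\phi^1_p$.

Fix a lattice edge $e=ac$ inside $\Lambda_r$, and let $K$ be the cluster of $g$. Consider
$$\Phi=1_{ag}+1_{cg}-\nu(a\leftrightarrow c\mid K).$$
This equals $1$ if $K$ contains $a$ or $c$, and by (4) it equals $-\tau_{E_K}(a,c)$ otherwise. So $\Phi$ is increasing, and $\nu(\Phi\mid B)\ge\nu(\Phi)$. Since $B$ is determined by the subgraph $K$, this says that
$$\nu(a\leftrightarrow c\mid B)-\nu(a\leftrightarrow c)\le\sum_{v\in\{a,c\}}\big(\nu(v\leftrightarrow g\mid B)-M\big).\tag{15}$$
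The left side is nonnegative by FKG. Under both measures, conditioning on the other edges gives
$$\Pr(e\text{ open})=p_e-\frac{p_e-t_e}{1-t_e}\Pr(a\not\leftrightarrow c),$$
and the fraction lies in $[0,1]$. Hence $\nu(e\text{ open}\mid B)-u$ is also at most the right side of (15). Take the limit, let $r\to\infty$, and use fact 4 to obtain (14).

**Step 2.** We show that
$$\gamma s\,(\theta-M_s)\le d\,(u^1-u_s),\qquad d\,(u_s-u^0)\le\gamma s.\tag{16}$$

For the first inequality, use (13) with $(\tilde\beta,\tilde h)=(\beta_0+\epsilon^2,\epsilon^2)$. Step 1 gives $\lim\tilde u\le u^1$.

For fixed $\epsilon$, let $\tilde p>p$ correspond to $\tilde\beta$. By repeated use of (3), the measure at $(\tilde\beta,\tilde h)$ dominates the product of $\phi^0_{\Lambda_r,\tilde p}$ with independent ghost edges of some density $\tilde\eta>0$. So for every $k$,
$$\tilde M\ge\big(1-(1-\tilde\eta)^k\big)\,\phi^0_{\Lambda_r,\tilde p}(\text{the cluster of }0\text{ has at least }k\text{ vertices}).$$
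Let $L$, then $r$, then $k$ tend to infinity. By fact 2, $\lim\tilde M\ge\theta$. Dividing (13) by $\epsilon$ and taking the limit gives the first inequality.

For the second, use (13) with $(\tilde\beta,\tilde h)=(\beta_0-\epsilon^2,0)$. Now $\tilde M=0$. Domination by wired boxes and fact 2 give $\lim\tilde u\le u^0$. Divide by $\epsilon$, take the limit, and use $M_s\le1$.

Combining (14) and (16) yields
$$0\le u^1-u_s\le2(\theta-M_s)\le\frac{2d}{\gamma s}\,(u^1-u_s).\tag{17}$$
In particular $M_s\le\theta$ for all $s$, and $u_s=u^1$ whenever $s>2d/\gamma$.

**Step 3.** We show that $u_{2s}=u^1$ implies $u_s=u^1$.

If $\theta=0$, this is immediate from (14). Suppose $\theta>0$. By (17), $M_{2s}=\theta$. By Step 1 and fact 3, $\mu_{2s}=\phi^1_p$.

Apply Lemma 7 at $\beta_0-\epsilon$, with the fields $s\epsilon$ and $2s\epsilon$. In the limit, $\kappa\to2$ and $\eta'\to0$. For each fixed $\ell$ the family $\mathcal F_\ell(0)$ is finite, so
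$$\theta\le2M_s\max_{F\in\mathcal F_\ell(0)}\frac{\phi^1_p(F\text{ closed})}{\mu_s(F\text{ closed})}.$$
As $M_s\le\theta$, some set $F_\ell$ of $\ell$ edges has ratio at least $1/2$. The ratio is decreasing in $F$. So every $F\subseteq F_\ell$ satisfies
$$\phi^1_p(F\text{ closed})\ge\tfrac12\,\mu_s(F\text{ closed})\ge\tfrac12(1-u_s)^{|F|},\tag{18}$$
where the last step is FKG, passed to the limit.

Fix $k$ and let $\ell\to\infty$. We can choose $F\subseteq F_\ell$ consisting of $k$ edges whose mutual distances tend to infinity. By tail triviality and backward martingale convergence, the $\phi_p^1$-probability that $e$ is closed, given all edges at distance more than $r$, converges in $L^1$ to $1-u^1$. By symmetry, the rate does not depend on $e$. Applying this to the $k$ edges in turn gives $\phi^1_p(F\text{ closed})\to(1-u^1)^k$.

By (18), $(1-u^1)^k\ge\frac12(1-u_s)^k$ for every $k$. Hence $u_s\ge u^1$, and so $u_s=u^1$.

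**Conclusion.** By Steps 2 and 3, $u_s=u^1$ for all $s=2^i$. The second inequality in (16) now reads $d\,(u^1-u^0)\le\gamma s$. Letting $s\to0$ gives $u^0=u^1$. ∎

### 5.3 Proof of Theorem 3(b)

Let $t=p/(p+q(1-p))$, and define
$$Q_r(p)=t\sum_{x\in\Lambda_r,\ y\notin\Lambda_r,\ x\sim y}\phi^0_{\Lambda_r,p}(0\leftrightarrow x).$$
Apply Theorem 4(b) in a large wired box, with $S=\Lambda_r$ and $b$ the wired boundary vertex. By fact 4, $\theta(p)=\phi_p(0\leftrightarrow\infty)$ satisfies $\theta(p)\le Q_r(p)\,\theta(p)$.

So $Q_r(p)\ge1$ for $p>p_c$, and by continuity $Q_r(p_c)\ge1$. It follows that
$$\sum_{x\in\partial\Lambda_r}\phi_{p_c}(0\leftrightarrow x)\ge\frac1{2d}\qquad\text{for every }r.$$
Hence $\chi(p_c)=\infty$.

Now work in the free box $\Lambda_r$. Theorem 4(a) with $f=N$, together with FKG and $\phi(e\text{ closed})\le1-t$, gives
$$\frac{\partial}{\partial t}\tau(a,b)=\frac{\operatorname{Cov}(N,1_{ab})}{t(1-t)}\le\sum_{(e,x,y)}\tau(a,x)\,\tau(y,b).$$
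Thus the locally Lipschitz function $\chi_r(t)=\max_a\sum_b\tau(a,b)$ satisfies $\chi_r'\le2d\chi_r^2$ almost everywhere. Let $t_c$ correspond to $p_c$. Integrating gives, for $t<t_c$,
$$\frac1{\chi_r(t)}\le\frac1{\chi_r(t_c)}+2d\,(t_c-t).$$
We have $\chi_r(t)\le\chi(p)$, and $\chi_r(t_c)\to\infty$ as $r\to\infty$. Finally, $\partial t/\partial p\le q\le2$, so $t_c-t\le2(p_c-p)$. Therefore $\chi(p)\ge1/(4d(p_c-p))$. ∎
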